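\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\bP}{\operatorname{bP}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\BSO}{\operatorname{BSO}}
\newcommand{\BSTop}{\operatorname{BSTop}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfU}{\mathbf{U}}
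\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{ncor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title[Mapping class groups are arithmetic up to the Milnor sphere]{Mapping class groups of simply connected high-dimensional manifolds are arithmetic\\ up to the Milnor sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite residual of the mapping class group of every closed simply connected smooth manifold of dimension $d\ge5$. It is trivial unless $d\equiv2\Mod{4}$, and then it is generated by a multiple of the Milnor sphere that depends only on the action on middle-dimensional rational cohomology. This gives a criterion for such a group to be commensurable with an arithmetic group. We also show that the topological mapping class group always is.
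\end{abstract}

\maketitle

Let $M$ be a closed simply connected smooth manifold of dimension $d\ge5$. By a theorem of Sullivan \cite[Theorem 13.3]{SullivanInf}, its mapping class group $\pi_0\Diff(M)$ differs from an arithmetic group only by finite index and a finite kernel. Call two groups \emph{commensurable} if they have isomorphic subgroups of finite index, and write $\fr(G)$ for the \emph{finite residual} of a group $G$, the intersection of its subgroups of finite index. Arithmetic groups have trivial finite residual, so $\pi_0\Diff(M)$ is commensurable with an arithmetic group if and only if $\fr(\pi_0\Diff(M))$ is trivial.

Krannich and Randal-Williams \cite{KRW} deduced from work of Deligne \cite{Deligne} that this fails for $W_g=\sharp^g S^n\times S^n$ when $n\equiv5\Mod{8}$ and $g\ge5$. Their elements of the finite residual lie in the image of the morphism
\[
\iota\colon\Theta_{d+1}\cong\pi_0\Diff_\partial(D^d)\lra\pi_0\Diff(M)
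\]
that extends diffeomorphisms of a disc by the identity. They come from the cyclic subgroup $\bP_{d+2}\le\Theta_{d+1}$ of homotopy spheres bounding parallelisable manifolds \cite{KervaireMilnor}, which is generated by the Milnor sphere for $d\equiv2\Mod{4}$, is generated by the Kervaire sphere for $d\equiv0\Mod{4}$, and vanishes for odd $d$. Krannich, Kupers, and Mezher \cite[Theorem 2.3]{KKM} have since shown that for all odd $n\ge3$ the finite residual of $\pi_0\Diff(W_g)$ is $\iota(\bP_{2n+2})$ if $g\ge2$ and trivial otherwise; see \cite{RW} for related results on hypersurfaces in $\mathbf{C}P^4$. The best general result is Mezher's \cite[Theorem C]{Mezher}: if $M$ is $2$-connected and $d\ge6$, then the finite residual is contained in $\iota(\Theta_{d+1})$.

In this note we determine the finite residual for all $M$. The answer involves one number. Suppose that $d=2n$ with $n$ odd, and let $G_M\le\Sp_{2g}(\bfZ)$ be the image of the orientation-preserving diffeomorphisms acting on $\oH^n(M;\bfZ)/\text{torsion}$. Meyer's signature class \cite{MeyerThesis} gives a morphism $\sgn\colon\oH_2(G')\ra\bfZ$ for every subgroup $G'$ of a symplectic group. We define $s(M)$ to be the largest divisor $s$ of $\lvert\bP_{d+2}\rvert$ for which
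\begin{equation}\label{equ:s}
\sgn(\oH_2(G'))\subset 8s\cdot\bfZ\quad\text{for some subgroup $G'\le G_M$ of finite index.}
\end{equation}
This condition holds for $s=1$, since the signature is divisible by $8$ on the theta subgroup \cite[Lemma 7.5]{GRW}. It is preserved by least common multiples, so it holds precisely for those divisors of $\lvert\bP_{d+2}\rvert$ that divide $s(M)$.

\begin{bigthm}\label{thm:smooth}
For a closed simply connected smooth manifold $M$ of dimension $d\ge5$, we have
\[
\fr(\pi_0\Diff(M))=\begin{cases}0&\text{if }d\not\equiv2\Mod{4},\\ \iota\big(s(M)\cdot\bP_{d+2}\big)&\text{if }d\equiv2\Mod{4}.\end{cases}
\]
In particular, $\pi_0\Diff(M)$ is commensurable with an arithmetic group if $d\not\equiv2\Mod{4}$.
\end{bigthm}

The number $s(M)$ depends only on the rational homotopy type of $M$ and its rational Pontryagin classes, and it is often easy to evaluate.

\begin{ncor}
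Let $M$ be as in Theorem~\ref{thm:smooth}, of dimension $2n$ with $n$ odd.
\begin{enumerate}
\item If $b_n(M)\le2$, then $\pi_0\Diff(M)$ is residually finite.
\item If $M$ has $W_2$ as a connected summand, then $\fr(\pi_0\Diff(M))=\iota(\bP_{2n+2})$.
\item If $2n=6$, then $\pi_0\Diff(M)$ is commensurable with an arithmetic group if and only if $b_3(M)\le2$ or $\iota$ is trivial.
\end{enumerate}
\end{ncor}

From dimension $10$ on, everything between the two extremes in the Corollary occurs too.

\begin{bigthm}\label{thm:realisation}
Let $d\equiv2\Mod{4}$ and $d\ge10$. For every subgroup $C\le\bP_{d+2}$ there is a closed simply connected stably parallelisable $d$-manifold $M$ such that $\iota$ is injective on $\bP_{d+2}$ and $\fr(\pi_0\Diff(M))=\iota(C)$.
\end{bigthm}

The first step in the proof of Theorem~\ref{thm:smooth} applies to homeomorphisms as well. It gives the following, which Mezher proved for smoothable $2$-connected manifolds of dimension at least $6$ using embedding calculus \cite[Theorems A and B]{Mezher}.

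\begin{bigthm}\label{thm:top}
For a closed simply connected topological manifold $M$ of dimension $d\ge5$, the group $\pi_0\Homeo(M)$ is residually finite and commensurable with an arithmetic group.
\end{bigthm}

\begin{nrem}
Theorem~\ref{thm:smooth} reduces the computation of $s(M)$ to a question about the arithmetic group $G_M$, which we do not answer for all arithmetic groups. For lattices in $\mathrm{SU}(k,1)$, for instance, it is tied to the residual finiteness of their central extensions; see \cite{Hill} for recent progress on that problem.
\end{nrem}

Our method is to approximate the stable normal bundle of $M$ by tangential structures with finite homotopy groups in the fibre, and to detect mapping classes by the bordism classes of their mapping tori. The approximation is a relative form of Sullivan's argument \cite[Theorem 3.2]{SullivanGen}, from which Serre \cite[p.\,108]{Serre} deduced residual finiteness for groups of homotopy equivalences. The use of mapping tori goes back to Kreck \cite{Kreck}. The remaining homotopy spheres are analysed by means of the signature and Brown's form of the Kervaire invariant \cite{Brown}.

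\medskip

We orient $M$ and write $\Gamma=\pi_0\Diff^+(M)$. Finite residuals are functorial and unchanged by passing to subgroups of finite index. So it suffices to consider $\Gamma$, and $\fr(\Gamma)$ is killed by every morphism from a subgroup of finite index to a finitely generated abelian group. We write $(-)^\wedge$ for profinite completion, and use freely that inverse limits are exact on towers of profinite groups. Up to and including Proposition~\ref{prop:upper}, the manifold $M$ may be topological, in which case $\Diff$ and $\BSO$ are to be read as $\Homeo$ and $\BSTop$. Transversality, surgery, and the $h$-cobordism theorem are then provided by \cite{KirbySiebenmann}.

\subsection*{Mapping tori}
Let $\theta\colon B\ra\BSO$ be a fibration with $B$ simply connected and of finite type. A \emph{$\theta$-structure} on an oriented manifold is a lift of its stable normal bundle along $\theta$. The associated bordism groups $\Omega_*^\theta$ are finitely generated. Let $S^\theta$ be the space of $\theta$-structures on $M$, fix $\ell\in S^\theta$, and set
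\[
\Pi^\theta=\pi_1(S^\theta,\ell)\quad\text{and}\quad\Gamma^\theta=\pi_1\big(S^\theta/\!\!/\Diff^+(M),\ell\big),
\]
where $/\!\!/$ denotes homotopy orbits. There is an exact sequence
\[
\Pi^\theta\lra\Gamma^\theta\lra\Gamma
\]
in which the image of the second map is the stabiliser of $[\ell]\in\pi_0S^\theta$.

Give $S^1$ the stable framing that extends over $D^2$. A lift $\alpha\in\Gamma^\theta$ of $f\in\Gamma$ then determines a $\theta$-structure on the mapping torus of $f$ which restricts to $\ell$ on a distinguished fibre, and all such $\theta$-structures arise in this way. We denote this $\theta$-manifold by $T_\alpha$. Two elements $\alpha,\beta\in\Gamma^\theta$ determine an $M$-bundle $E_{\alpha,\beta}$ over a pair of pants $Y\subset\bfR^2$, which is a $\theta$-manifold with boundary $T_{\alpha\beta}\sqcup-T_\alpha\sqcup-T_\beta$. We thus have a morphism
\[
t\colon\Gamma^\theta\lra\Omega^\theta_{d+1},\quad\alpha\longmapsto[T_\alpha].
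\]
The basic example is the stable normal bundle $\nu\colon M\ra\BSO$ itself, made into a fibration, with the tautological $\nu$-structure $\ell$ on $M$.

Let $P$ be the framed $(d+2)$-manifold given by the $E_8$-plumbing if $d\equiv2\Mod{4}$, by the Kervaire plumbing if $d\equiv0\Mod{4}$, and by a disc if $d$ is odd. Let $\Sigma\in\Gamma$ be the generator of $\iota(\bP_{d+2})$ for which the mapping torus of $f\Sigma$ is the connected sum of that of $f$ with $\partial P$. In the topological case $\Sigma=1$, by the Alexander trick. For $a\in\bfZ$ we write $W\natural aP$ for the boundary connected sum of $W$ with $\lvert a\rvert$ copies of $\pm P$, formed away from the distinguished fibre.

\begin{lem}\label{lem:surgery}
Let $\alpha\in\Gamma^\nu$ be a lift of $f\in\Gamma$ and let $W$ be a $\nu$-nullbordism of $T_\alpha$. There is an $a\in\bfZ$ such that $f=\Sigma^a$ and such that $W\natural(-a)P$ is $\nu$-bordant, relative to its boundary, to a manifold $W'$ with $(W',\partial W')\simeq(M\times D^2,M\times S^1)$.
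\end{lem}

\begin{proof}
The $\nu$-structure gives a map $W\ra M$ which is homotopic to the identity on the distinguished fibre. Together with an extension $W\ra D^2$ of the projection $T_\alpha\ra S^1$, it defines a degree one normal map $(W,T_\alpha)\ra(M\times D^2,M\times S^1)$. On the boundary this is a fibre homotopy equivalence over $S^1$. Its surgery obstruction lies in $L_{d+2}(\bfZ)$, which is generated by the obstruction of $P$, so the obstruction of $W\natural(-a)P$ vanishes for some $a$. Simply connected surgery \cite[Chapter II]{Browder} yields $W'$.

The boundary of $W'$ is the mapping torus of $f\Sigma^{-a}$, and the inclusion of a fibre into $W'$ is a homotopy equivalence. So $W'$ is a relative $h$-cobordism between the parts of $\partial W'$ lying over two disjoint arcs. A trivialisation of this $h$-cobordism restricts to a pseudoisotopy from $f\Sigma^{-a}$ to the identity. As $M$ is simply connected and $d\ge5$, pseudoisotopy implies isotopy, by \cite{Cerf} in the smooth case and by \cite{Pedersen} in the topological case.
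\end{proof}

\subsection*{Finite approximations}
A space is \emph{$\pi$-finite} if it has finitely many components and nontrivial homotopy groups, and all of the latter are finite.

\begin{lem}\label{lem:tower}
There is a tower of fibrations $\cdots\ra B_1\ra B_0=\BSO$ of simply connected spaces, with compatible lifts $\ell_j\colon M\ra B_j$ of $\nu$, such that the fibre $F_j$ of $\theta_j\colon B_j\ra\BSO$ is $\pi$-finite and the map
\[
\colim_j\oH^*(B_j;\bfF_p)\lra\oH^*(M;\bfF_p)
\]
is an isomorphism for all primes $p$. The map $\ell_j^*$ is surjective on $\bfF_2$-cohomology for $j\ge d$.
\end{lem}

\begin{proof}
Suppose that $B_{j-1}$ has been constructed. For $2\le i\le j$ and $p\le j$ there are finitely many classes in $\oH^i(B_{j-1};\bfF_p)$ that vanish on $M$. They define a map to a product of Eilenberg--MacLane spaces. Let $B'$ be the universal cover of its homotopy fibre, and lift $\ell_{j-1}$ to $B'$. Let $B_j$ be the product of $B'$ with one copy of $K(\bfF_p,i)$ for each class in $\oH^i(M;\bfF_p)$ with $2\le i\le j$ and $p\le j$, and use these classes to define $\ell_j$. The fibre of $B_j\ra B_{j-1}$ is $\pi$-finite. By construction every class on $M$ is eventually hit, and every class vanishing on $M$ is eventually killed.
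\end{proof}

We fix such a tower, use $\ell_j$ as the base point of $S^{\theta_j}$, and regard $\nu$-manifolds as $\theta_j$-manifolds.

\begin{lem}\label{lem:approx}\
\begin{enumerate}
\item The sets $\pi_0S^{\theta_j}$ are finite, and $[\ell]$ is the only element of $\pi_0S^\nu$ that maps to $[\ell_j]$ for all $j$.
\item For every $j$ there is a $j'\ge j$ such that $\Pi^{\theta_{j'}}$ and $\Pi^\nu$ have the same image in $\Pi^{\theta_j}$.
\item For a pointed space $X$ of finite type, the map $\widetilde{\Omega}^\nu_i(X)^\wedge\ra\lim_j\widetilde{\Omega}^{\theta_j}_i(X)^\wedge$ is an isomorphism for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
A map from a simply connected space of finite type to a tower of such spaces which induces isomorphisms on $\bfF_p$-cohomology in the colimit, for all $p$, induces isomorphisms on completed homotopy groups in the limit \cite[Theorems 4.3 and 6.7]{ArtinMazur}. Thus $\pi_r(M)^\wedge\cong\lim_j\pi_r(B_j)^\wedge$. Let $F$ be the fibre of $\nu$. It is connected, and its homotopy groups are finitely generated and abelian. The five lemma gives $\pi_r(F)^\wedge\cong\lim_j\pi_r(F_j)$, and hence
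\begin{equation}\label{equ:coeff}
\oH^*(M;\pi_rF)^\wedge\cong\lim\nolimits_j\oH^*(M;\pi_rF_j)\quad\text{for }r\ge1.
\end{equation}

Let $S^r$ and $S^r_j$ be the spaces of lifts of $\nu$ to the Moore--Postnikov stages of $\nu$ and $\theta_j$ with fibres $\tau_{\le r}F$ and $\tau_{\le r}F_j$. These spaces are contractible for $r=0$, and for $r\ge d+2$ they have the same $\pi_0$ and $\pi_1$ as $S^\nu$ and $S^{\theta_j}$. The spaces $S^r_j$ are $\pi$-finite. As $M$, $B_j$, and $\BSO$ are simply connected, the Moore--Postnikov towers are principal. So there is an exact sequence of groups
\[
\oH^{r-1}(M;\pi_rF)\lra\pi_1S^r\lra\pi_1S^{r-1}\overset{\partial}{\lra}\oH^r(M;\pi_rF),
\]
and the fibre of $\pi_0S^r\ra\pi_0S^{r-1}$ over the base point is $\coker(\partial)$. This maps compatibly to the analogous data for the $S^r_j$, with boundary maps $\partial_j$. We show by induction on $r$ that
\begin{enumerate}[label=(\alph*)]
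\item only the base point of $\pi_0S^r$ maps to the base point of $\pi_0S^r_j$ for all $j$, and
\item $\pi_1S^r$ has dense image in $\lim_j\pi_1S^r_j$.
\end{enumerate}

Assume this for $r-1$ and put $\partial_\infty=\lim_j\partial_j$. By (b) and \eqref{equ:coeff}, the image of $\partial_\infty$ is $\im(\partial)^\wedge\le\oH^r(M;\pi_rF)^\wedge$. Therefore $\lim_j\coker(\partial_j)=\coker(\partial)^\wedge$. The finitely generated abelian group $\coker(\partial)$ injects into its completion, which proves (a) for $r$. Next, $(\pi_1S^{r-1})^\wedge$ surjects onto $\lim_j\pi_1S_j^{r-1}$, and the kernel of $(\pi_1S^{r-1})^\wedge\ra\im(\partial)^\wedge$ is the closure of $\ker(\partial)$ by right exactness of completion. So $\ker(\partial)$ has dense image in $\ker(\partial_\infty)$. The closure of the image of $\pi_1S^r$ in $\lim_j\pi_1S^r_j$ thus surjects onto $\ker(\partial_\infty)$. By \eqref{equ:coeff} it also contains the image of $\lim_j\oH^{r-1}(M;\pi_rF_j)$. This proves (b) for $r$.

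Part (i) follows from (a). Part (ii) follows from (b), because in a tower of finite groups the images in a fixed stage stabilise to the image of the limit.

For (iii), consider the maps of Thom spectra $\mathrm{M}\nu\wedge X\ra\mathrm{M}\theta_j\wedge X$. By Lemma~\ref{lem:tower} and the Thom and K\"unneth isomorphisms, they induce in the limit an isomorphism on homology with any finite coefficients. The Atiyah--Hirzebruch spectral sequences for stable homotopy with $\bfZ/k$-coefficients consist of finite groups, so they commute with the limit over $j$. We obtain an isomorphism on homotopy groups with $\bfZ/k$-coefficients, and (iii) follows by taking the limit over $k$.
\end{proof}

We will use (iii) in two ways. Firstly, if $\widetilde{\Omega}^\nu_i(X)$ is finite, then it injects into $\widetilde{\Omega}^{\theta_j}_i(X)$ for large $j$. This applies to $\Omega^\nu_{d+1}$, since $\oH_{d+1}(M;\bfQ)=0$. Secondly, a morphism from $\Omega_i^{\theta_j}$ to a finite group that vanishes on $\Omega_i^\nu$ also vanishes on $\Omega_i^{\theta_{j'}}$ for large $j'$, by compactness.

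\begin{prop}\label{prop:upper}
The finite residual $\fr(\Gamma)$ is contained in $\langle\Sigma\rangle$.
\end{prop}

\begin{proof}
Let $f\in\fr(\Gamma)$. The stabiliser $\Gamma_j\le\Gamma$ of $[\ell_j]$ has finite index, so it contains $f$ for all $j$. By Lemma~\ref{lem:approx}~(i) the class $f$ fixes $[\ell]$, so it has a lift $\alpha\in\Gamma^\nu$. Choose $j$ such that $\Omega^\nu_{d+1}\ra\Omega^{\theta_j}_{d+1}$ is injective, and then $j'$ as in Lemma~\ref{lem:approx}~(ii). The map $t$ induces a morphism
\[
\Gamma_{j'}\lra\Omega^{\theta_{j'}}_{d+1}/t(\Pi^{\theta_{j'}})
\]
to a finitely generated abelian group, which must kill $f$. So the image of $t(\alpha)$ in $\Omega_{d+1}^{\theta_{j'}}$ lies in $t(\Pi^{\theta_{j'}})$. By the choice of $j'$ its image in $\Omega_{d+1}^{\theta_j}$ comes from $t(\Pi^\nu)$, and by the choice of $j$ we get $t(\alpha)\in t(\Pi^\nu)$. After changing the lift $\alpha$ we therefore have $t(\alpha)=0$, and Lemma~\ref{lem:surgery} applies.
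\end{proof}

\subsection*{The signature and the Kervaire invariant}
In this section $M$ is smooth of even dimension $d=2n$, and $\Sigma\in\Gamma$ has order $N>1$. We put $m=n+1$ and distinguish two cases.
\begin{itemize}
\item If $n$ is odd, let $A=\bfZ/8N$ and $\varepsilon=8$. For $f,g\in\Gamma$ let $\tau(f,g)$ be the signature of the cup product form on $\oH^1(Y,\partial Y;\oH^n(M;\bfR))$, where the local system on the pair of pants has monodromies $f$ and $g$. This is Meyer's cocycle \cite{Meyer}: it is pulled back from a normalised $2$-cocycle on $G_M$ that represents $\pm\sgn$. Cohomology has real coefficients in this case.
\item If $n$ is even, so $N=2$, let $A=\bfZ/8$, $\varepsilon=4$, and $\tau=0$. Cohomology has $\bfF_2$-coefficients in this case.
\end{itemize}
In both cases $\varepsilon\in A$ has order $N$. We call a compact $2m$-dimensional $\theta_j$-manifold \emph{admissible} if each of its boundary components has the form $\pm T_\alpha$ with $t(\alpha)=0$.

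\begin{lem}\label{lem:invariant}
There is a $j_0$ and an invariant $I(W)\in A$ of admissible $\theta_j$-manifolds for $j\ge j_0$, compatible with the maps in the tower, with the following properties.
\begin{enumerate}
\item It is additive under disjoint union, satisfies $I(-W)=-I(W)$, and is a bordism invariant of closed manifolds. If $W_1$ and $W_2$ are glued along their entire boundaries, then $I(W_1\cup W_2)=I(W_1)+I(W_2)$.
\item We have $I(W\natural aP)=I(W)+a\varepsilon$ if $\partial W$ is connected and nonempty, and $I(W)=0$ if the map $\oH^m(W,\partial W)\ra\oH^m(W)$ is zero.
\item If $\alpha,\beta\in\ker(t)$ are lifts of $f,g\in\Gamma$, then $I(E_{\alpha,\beta})=\tau(f,g)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof for odd $n$]
Let $I$ be the signature modulo $8N$. Part (ii) is clear, and (i) follows from Novikov additivity. For $E=E_{\alpha,\beta}$, the Serre spectral sequence of $(E,\partial E)$ over $(Y,\partial Y)$ is concentrated in columns $1$ and $2$. By multiplicativity, the cup product form on $\oH^m(E,\partial E)$ is pulled back from the quotient $\oH^1(Y,\partial Y;\oH^n(M))$. This gives (iii), up to a universal sign which we absorb into $\tau$.
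\end{proof}

\begin{proof}[Proof for even $n$]
Let $K=K(\bfF_2,m)$. For a compact $2m$-dimensional $\theta$-manifold $W$, a class $x\in\oH^m(W,\partial W)$ defines an element $Q(x)\in\widetilde{\Omega}^\theta_{2m}(K)$. This element is unchanged if $x$ is extended by zero along a codimension zero embedding. Let $\lambda\in\widetilde{\Omega}^\theta_{2m}(K)$ be the image of the nonzero element of the framed bordism group $\widetilde{\Omega}^{\mathrm{fr}}_{2m}(K)\cong\bfZ/2$. We use the following results of Brown \cite[\S1]{Brown}.
\begin{itemize}
\item We have $Q(x+y)=Q(x)+Q(y)+\langle xy,[W]\rangle\cdot\lambda$. (The case with boundary follows from the closed case by doubling.)
\item The element $\lambda$ is nonzero if the Wu class $v_{m+1}$ of $\theta$ vanishes.
\item For framed manifolds, $Q$ is Kervaire's quadratic form.
\end{itemize}

As $m+1>d/2$, we have $\lambda\neq0$ for $\theta=\nu$. For $x\in\oH^{n-1}(M)$, consider the class $x\times[D^2]\in\oH^m(M\times D^2,M\times S^1)$. Products of these classes vanish, so the elements $Q(x\times[D^2])$ form a subgroup $U\le\widetilde{\Omega}^\nu_{2m}(K)$. Capping with the fundamental class of $K$ defines a morphism $\widetilde{\Omega}^\nu_{2m}(K)\ra\oH_m(M)$. It sends $\lambda$ to zero and $Q(x\times[D^2])$ to the Poincar\'e dual of $x$, so $\lambda\notin U$. Hence there is a morphism $h\colon\widetilde{\Omega}^\nu_{2m}(K)\ra\bfQ/\bfZ$ with $h(\lambda)=1/2$ and $h(U)=0$. The group $\widetilde{\Omega}^\nu_{2m}(K)$ is finite, so it injects into $\widetilde{\Omega}^{\theta_{j_0}}_{2m}(K)$ for some $j_0\ge d$, and $h$ extends to the latter group. On every $\theta_j$-manifold with $j\ge j_0$ we obtain a function
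\[
q=hQ\colon\oH^m(W,\partial W)\lra\bfQ/\bfZ\quad\text{with}\quad q(x+y)=q(x)+q(y)+\tfrac12\langle xy,[W]\rangle.
\]
The radical of the cup product form is the image of $\delta\colon\oH^n(\partial W)\ra\oH^m(W,\partial W)$, and $q$ is additive on it.

We claim that $q\delta=0$ if $W$ is admissible. Let $T=\pm T_\alpha$ be a boundary component and $y\in\oH^n(T)$. The class $\delta y$ is extended by zero from a collar of $T$, so $q(\delta y)$ depends only on $T$ and $y$. By the Wang sequence and the surjectivity of $\ell_j^*$, the group $\oH^n(T)$ is spanned by two kinds of classes. The first are those pulled back from $B_j$. For these we may compute $q(\delta y)$ in a $\theta_j$-nullbordism of $T$, where $y$ extends and so $\delta y=0$. The second are the images of classes $x\in\oH^{n-1}(M)$ under the Gysin map of the distinguished fibre. For these $\delta y$ is the extension by zero of $x\times[D^2]$, so $q(\delta y)\in h(U)=0$. This proves the claim.

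For admissible $W$, the function $q$ thus descends to a quadratic refinement of a nondegenerate form. By \cite[Theorem 1.20]{Brown}, the Gauss sum
\[
\gamma(W)=\sum\nolimits_x\exp(2\pi i\,q(x))
\]
is a positive real multiple of $\exp(2\pi i\,I(W)/8)$ for a unique $I(W)\in\bfZ/8$. On closed manifolds this is Brown's bordism invariant. Gauss sums are multiplicative under orthogonal sums and are conjugated by $q\mapsto-q$. The Gauss sum of $P$ is negative, since $P$ has Arf invariant one. Together with the claim, this proves (ii) and all of (i) except for the gluing formula.

For the latter, let $X=W_1\cup_TW_2$ and let $V\le\oH^m(X)$ be the kernel of the restriction to $T$. It is the image of the orthogonal sum $\oH^m(W_1,T)\oplus\oH^m(W_2,T)$ under a map that preserves $q$. By Poincar\'e duality, $V^\perp$ consists of the extensions by zero of the classes $\delta y$ for $y\in\oH^n(T)$, so $q$ vanishes on $V^\perp$. Averaging the sum $\gamma(X)$ over translations by $V^\perp$ cancels the terms with $x\notin V$. So $\gamma(X)=\sum_{x\in V}\exp(2\pi i\,q(x))$, which is a positive multiple of $\gamma(W_1)\gamma(W_2)$.

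Finally, as $\ell_j^*$ is surjective, the Leray--Hirsch theorem applies to $E=E_{\alpha,\beta}$. It identifies the map $\oH^*(E,\partial E)\ra\oH^*(E)$ with the tensor product of $\oH^*(M)$ and $\oH^*(Y,\partial Y)\ra\oH^*(Y)$. The latter map is zero because $Y$ is planar, so (iii) follows from (ii).
\end{proof}

\begin{prop}\label{prop:phi}
There is a subgroup $\Gamma'\le\Gamma$ of finite index containing $\Sigma$ and a function $\varphi\colon\Gamma'\ra A$ such that
\[
\varphi(fg)=\varphi(f)+\varphi(g)+\tau(f,g)\quad\text{and}\quad\varphi(\Sigma^a)=a\varepsilon.
\]
\end{prop}

\begin{proof}
In the situation of Lemma~\ref{lem:surgery}, parts (i) and (ii) of Lemma~\ref{lem:invariant} give $I(W)-a\varepsilon=I(W')=0$. Since $\varepsilon$ and $\Sigma$ have the same order, we conclude that
\begin{equation}\label{equ:vanishing}
I(W)=0\quad\text{if $W$ is a $\nu$-nullbordism of $T_\alpha$ and $\alpha\in\Gamma^\nu$ maps to $1\in\Gamma$.}
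\end{equation}
Applying this to the disjoint union of $M\times D^2$ with a closed $\nu$-manifold shows that $I$ vanishes on $\Omega^\nu_{d+2}$. By Lemma~\ref{lem:approx}~(iii) there is a $j_1\ge j_0$ such that $I$ vanishes on $\Omega^{\theta_{j_1}}_{d+2}$ and $\Omega^\nu_{d+1}\ra\Omega^{\theta_{j_1}}_{d+1}$ is injective.

For $j\ge j_1$ and $\alpha\in\ker(t)\le\Gamma^{\theta_j}$, define $\varphi(\alpha)=I(W_\alpha)$, where $W_\alpha$ is a $\theta_j$-nullbordism of $T_\alpha$. As $I$ vanishes on closed $\theta_j$-manifolds, this does not depend on $W_\alpha$, and it is compatible with the maps in the tower. Closing up $E_{\alpha,\beta}$ by $W_\alpha$, $W_\beta$, and $-W_{\alpha\beta}$ shows that
\[
\varphi(\alpha\beta)=\varphi(\alpha)+\varphi(\beta)+\tau(f,g)
\]
for lifts $\alpha,\beta\in\ker(t)$ of $f,g\in\Gamma$.

Using Lemma~\ref{lem:approx}~(ii), choose $j\ge j_1$ such that $\Pi^{\theta_j}$ and $\Pi^\nu$ have the same image in $\Pi^{\theta_{j_1}}$. Let $\Gamma'\le\Gamma$ be the image of $\ker(t)\le\Gamma^{\theta_j}$. The map $\theta_j$ is a rational equivalence and $d+1$ is odd, so $\Omega^{\theta_j}_{d+1}$ is finite and $\Gamma'$ has finite index. Suppose that $\alpha\in\ker(t)$ maps to $1\in\Gamma$. It then comes from $\Pi^{\theta_j}$, so its image in $\Gamma^{\theta_{j_1}}$ comes from some $\alpha'\in\Pi^\nu$. We have $t(\alpha')=0$ by the choice of $j_1$, so $\varphi(\alpha)=0$ by \eqref{equ:vanishing}. Since $\tau(f,1)=0$, it follows that $\varphi$ descends to $\Gamma'$. The nullbordism $(M\times D^2)\natural aP$ shows that $\Sigma^a\in\Gamma'$ and $\varphi(\Sigma^a)=a\varepsilon$.
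\end{proof}

\subsection*{Arithmetic groups}
We need Sullivan's theorem in the following form \cite[\S13]{SullivanInf} (see \cite[Theorem 6.2]{Hain} for this formulation). The homotopy classes of self-equivalences of the rationalisation $M_\bfQ$ that fix the fundamental class and the Pontryagin classes form a linear algebraic $\bfQ$-group, which acts algebraically on $\oH^*(M;\bfQ)$. There is a linear algebraic $\bfQ$-group $\bfG$ surjecting onto it, and a lift
\[
\rho\colon\Gamma\lra\bfG(\bfQ)
\]
of the action on $M_\bfQ$ with finite kernel and arithmetic image.

Arithmetic groups are finitely generated, residually finite, and virtually torsion free, and surjections of algebraic groups take arithmetic subgroups to arithmetic subgroups \cite[\S1]{Serre}. So for $d=2n$ with $n$ odd, $G_M$ is an arithmetic subgroup of the image of $\bfG$ in $\Sp(\oH^n(M;\bfQ))$. As \eqref{equ:s} only depends on $G_M$ up to finite index, this proves the rational invariance of $s(M)$ asserted in the introduction.

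We also use Meyer's formula $\sgn=-4c_1$, where $c_1$ is pulled back from the classifying space of the Lie group $\Sp_{2g}(\bfR)$ (see \cite[\S4]{MeyerThesis} and \cite{KRW}).

\begin{lem}\label{lem:levi}
Let $\varrho\colon\bfG\ra\Sp_{2g}$ be a morphism of linear algebraic $\bfQ$-groups and let $\Lambda\le\bfG(\bfQ)$ be arithmetic. There is a subgroup $G'\le\varrho(\Lambda)$ of finite index with $\sgn(\oH_2(G'))\subset\sgn(\varrho_*\oH_2(\Lambda))$.
\end{lem}

\begin{proof}
We may assume that $\bfG$ is connected. A Levi decomposition $\bfG=\bfU\rtimes\bfL$ induces one of the image, $\bfH=\varrho(\bfG)=\varrho(\bfU)\rtimes\varrho(\bfL)$. Let $p\colon\bfH\ra\varrho(\bfL)\le\bfH$ be the projection. The real points of $\varrho(\bfU)$ are contractible, so $p$ induces a self-map of the classifying space of the Lie group $\bfH(\bfR)$ that is homotopic to the identity. By Meyer's formula, $\sgn(x)=\sgn(p_*x)$ for every class $x$ in the second homology of a subgroup of $\bfH(\bfQ)$.

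As $\bfL$ is reductive, it has a connected normal subgroup $\bfL'$ that maps onto $\varrho(\bfL)$ with finite kernel. Choose a torsion free subgroup $\Lambda'\le\Lambda\cap\bfL'(\bfQ)$ of finite index. It maps isomorphically onto $\varrho(\Lambda')$. Both $\varrho(\Lambda')$ and $p\varrho(\Lambda)$ are arithmetic in $\varrho(\bfL)$, so $G'=\varrho(\Lambda)\cap p^{-1}(\varrho(\Lambda'))$ has finite index in $\varrho(\Lambda)$. For $x\in\oH_2(G')$, the class $p_*x$ lies in $\oH_2(\varrho(\Lambda'))\cong\oH_2(\Lambda')$, so it comes from $\oH_2(\Lambda)$.
\end{proof}

Deligne's theorem \cite{Deligne} says that for $g\ge2$ the central extension of $\Sp_{2g}(\bfZ)$ by $\bfZ$ classified by $c_1$ has finite residual $2\cdot\bfZ$. The preimage of a subgroup $G'$ of finite index is finitely generated, so $2\in\bfZ$ is a product of commutators in this preimage. This gives a class in $\oH_2(G')$ on which $c_1$ takes the value $\pm2$. Hence
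\begin{equation}\label{equ:deligne}
8\in\sgn(\oH_2(G'))\quad\text{for all $G'\le\Sp_{2g}(\bfZ)$ of finite index, if $g\ge2$.}
\end{equation}

\subsection*{Proofs of the Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Residual finiteness follows from Proposition~\ref{prop:upper}, as $\Sigma=1$. Sullivan's theorem that $\pi_0\Homeo(M)$ is commensurable up to finite kernel with an arithmetic group holds in this generality (see \cite[Remark 1.2 (ii)]{Kupers}). For residually finite groups this implies commensurability, as explained in \cite{KRW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By Proposition~\ref{prop:upper} we have $\fr(\Gamma)=\langle\Sigma^e\rangle$ for a divisor $e$ of the order $N$ of $\Sigma$. There is nothing more to show if $N=1$, in particular if $d$ is odd, so assume that $N>1$. If $d\equiv0\Mod{4}$, then the function $\varphi\colon\Gamma'\ra\bfZ/8$ of Proposition~\ref{prop:phi} is a morphism which is injective on $\langle\Sigma\rangle$. So $\fr(\Gamma)$ is trivial.

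Now let $d\equiv2\Mod{4}$ and $s=s(M)$. We have to show that $e=\gcd(s,N)$. Write $\bar f\in G_M$ for the image of $f\in\Gamma$. By Proposition~\ref{prop:phi}, the map $f\mapsto(\varphi(f),\bar f)$ is a morphism from $\Gamma'$ to the central extension of $G_M$ by $\bfZ/8N$ defined by $\tau$, and it sends $\Sigma^a$ to $(8a,1)$. A relation $\prod_i[f_i,g_i]=\Sigma^a$ in $\Gamma'$ gives a relation $\prod_i[\bar f_i,\bar g_i]=1$ and hence a class $x\in\oH_2(G_M)$. The corresponding product of commutators in the central extension is the value of the extension class on $x$, up to sign. Therefore
\begin{equation}\label{equ:commutator}
\sgn(x)\equiv\pm8a\Mod{8N}.
\end{equation}

Let $G'\le G_M$ be as in \eqref{equ:s} and let $\Gamma_1'\le\Gamma'$ be its preimage. This group is finitely generated and has finite index, so $\Sigma^e$ vanishes in its abelianisation. Thus $\Sigma^e$ is a product of commutators in $\Gamma'_1$. The resulting class $x$ comes from $\oH_2(G')$, so \eqref{equ:commutator} shows that $\gcd(s,N)$ divides $e$.

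Conversely, the finite group $\ker(\rho)$ contains $\fr(\Gamma)$, and $\Gamma/\fr(\Gamma)$ is residually finite. So there is a subgroup $\Gamma'_2\le\Gamma'$ of finite index with $\Gamma_2'\cap\ker(\rho)=\langle\Sigma^e\rangle$. The group $\Lambda=\rho(\Gamma_2')\cong\Gamma_2'/\langle\Sigma^e\rangle$ is arithmetic in $\bfG$. Every class in $\oH_2(\Lambda)$ is given by a product of commutators that is trivial in $\Lambda$. It lifts to a relation $\prod_i[f_i,g_i]=\Sigma^a$ in $\Gamma'_2$ with $e\mid a$. As $e$ divides $N$, it follows from \eqref{equ:commutator} that the signature is divisible by $8e$ on $\oH_2(\Lambda)$. By Lemma~\ref{lem:levi} the same holds on a subgroup of finite index of $G_M$. Since $e$ divides $\lvert\bP_{d+2}\rvert$, it divides $s$, and so $e=\gcd(s,N)$.
\end{proof}

\begin{proof}[Proof of the Corollary]
In (i) the group $G_M$ is virtually free, so $s(M)=\lvert\bP_{d+2}\rvert$. In (ii) it contains the theta subgroup of $\Sp_4(\bfZ)$, acting on the cohomology of the summand $W_2$ \cite[Theorem 2]{Kreck}, so $s(M)=1$ by \eqref{equ:deligne}. For (iii), we have $\Theta_7=\bP_8$, and Wall \cite[Theorem 1]{Wall} showed that $M\cong M_0\sharp W_g$ with $2g=b_3(M)$. So one of (i) and (ii) applies.
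\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realisation}]
Write $d=2n=6+4k$ and $C=r\cdot\bP_{d+2}$ for a divisor $r$ of $\lvert\bP_{d+2}\rvert$. Let
\[
X=W_2\times R,\quad\text{where}\quad W_2=\sharp^2S^3\times S^3\quad\text{and}\quad R=\sharp^r\mathbf{C}P^{2k}.
\]

We first replace $X$ by a framed manifold, as in the proof of \cite[Theorem 13.2]{SullivanInf}. Framed bordism agrees rationally with homology, so there is a map $u\colon M\ra X$ of nonzero degree from a closed stably framed manifold. After passing to a multiple, $M$ bounds a stably framed manifold. Framed surgeries make $u$ an $n$-connected map. By Poincar\'e duality, the kernel of $u$ on rational homology is then concentrated in degree $n$, where it is a symplectic vector space spanned by the image of $\pi_{n+1}(u)$. Choose elements of $\pi_{n+1}(u)$ that give a basis of a Lagrangian, and double them so that their $\bfZ/2$-valued self-intersections vanish. They are then represented by disjoint framed embedded spheres, and surgery on these kills the kernel. So we may assume that $M$ is simply connected, that $u$ is a rational equivalence, and that $M=\partial V$ for a stably framed manifold $V$.

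Next we show that $s(M)=r$. We have $\oH^n(M;\bfQ)\cong\oH^3(W_2;\bfQ)\otimes\oH^{2k}(R;\bfQ)$, and we let $\Sp_4$ act on the first factor. This is an orthogonal sum of $r$ copies of the standard representation, so its signature class is $\pm r\cdot\sgn$. The Pontryagin classes of $M$ vanish, and diffeomorphisms of $W_2$ act on $M_\bfQ\simeq X_\bfQ$. So the image of $\bfG$ contains $\Sp_4$, and $G_M$ contains a subgroup of finite index of $\Sp_4(\bfZ)$. On the other hand, $\Gamma$ acts on $\oH^*(M;\bfQ)$ by ring automorphisms preserving a lattice. On $\oH^2(M;\bfQ)=\oH^2(R;\bfQ)$ it therefore preserves the map $y\mapsto y^{2k}$ up to sign. In the standard basis this map is the definite form $\sum_it_i^{2k}$, so $\Gamma$ acts on $\oH^2(M;\bfQ)$ through a finite group. The kernel of this action fixes the subring $\oH^*(R;\bfQ)$, so it acts on $\oH^n(M;\bfQ)$ through $\Sp_4(\bfQ)$, preserving a lattice. Thus $G_M$ and $\Sp_4(\bfZ)$ share a subgroup of finite index. Now $s(M)=r$ follows from \eqref{equ:deligne} and the divisibility of the signature by $8$ on the theta subgroup.

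By Theorem~\ref{thm:smooth}, it remains to show that $\iota$ is injective on $\bP_{d+2}$. If $\Sigma^a=1$, then the boundary of $(M\times D^2)\natural aP$ is diffeomorphic to $M\times S^1$, so we can form the closed manifold
\[
Z=\big((M\times D^2)\natural aP\big)\cup-(V\times S^1).
\]
Both spin structures on $M\times S^1$ extend over $V\times S^1$, so $Z$ is spin. It is a union of two stably parallelisable manifolds, so its decomposable Pontryagin numbers vanish. Brumfiel \cite{Brumfiel} showed that the signature of a closed spin manifold with this property is divisible by $8\lvert\bP_{d+2}\rvert$. By Novikov additivity $Z$ has signature $8a$, so $\lvert\bP_{d+2}\rvert$ divides $a$.
\end{proof}

\end{document}
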